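\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{prop*}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbf C}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Minimizing hypersurfaces with non-subanalytic singular sets]{Minimizing hypersurfaces\\ with non-subanalytic singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular set of an area-minimizing hypersurface in Euclidean space need not be subanalytic, even after a smooth change of coordinates. Examples exist in every dimension $n\ge31$, and their singular sets have the largest possible dimension $n-7$. In $\R^{32}$ these sets are tangent, to an irrational order, to the cone over a focal submanifold of an isoparametric foliation.
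\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Federer \cite{F}, the singular set of an $n$-dimensional area-minimizing hypersurface has dimension at most $n-7$. Products of the Simons cone \cite{BDG} with Euclidean spaces attain this bound. The singular set is also rectifiable, by Simon \cite{S1} and Naber--Valtorta \cite{NV}. How much further structure it has is an old problem; see for instance Almgren's Problem 5.4 in \cite{B}.

For smooth ambient metrics it can be very wild. Simon \cite{S2} realized any closed subset of a linear space as the singular set of a stable minimal hypersurface, and Liu \cite{L2} showed that such examples can be taken area-minimizing. Related constructions are in \cite{L1,HS}. All of them depend on adjusting a metric which is not real analytic. As stressed in \cite{S2}, they leave open what happens for analytic metrics, and for the Euclidean metric in particular.

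There the natural guess is that singular sets are subanalytic. Liu observed in \cite{L1} that, to his knowledge, all earlier singularities of area-minimizers were subanalytic up to diffeomorphism. The Euclidean hypersurfaces with isolated singularities of \cite{CHS,Sz} and the algebraic cones of \cite{R,C} fit this picture. So does the recent work \cite{MP,An} on singular strata with cylindrical tangent cones.

We show that the guess fails, already in codimension one.

\begin{thm}\label{t1}
For every $n\ge31$ there is an area-minimizing hypersurface in a ball of Euclidean $\R^{n+1}$ whose singular set has dimension $n-7$ and is not subanalytic. No $C^\infty$ local diffeomorphism makes this set subanalytic near the center of the ball.
\end{thm}

Here an area-minimizing hypersurface is the boundary of a perimeter-minimizing set. It then minimizes mass among integral currents as well \cite{S0}.

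Our examples come from an isoparametric foliation of $S^{31}$ of OT-FKM type. Let $P_1,\dots,P_8$ be a symmetric Clifford system on $\R^{32}$, and put
\[
P(y)=\big(\langle P_1y,y\rangle,\dots,\langle P_8y,y\rangle\big)\in\R^8 .
\]
Then $P^{-1}(0)$ is the cone $C(M_+)$ over a focal submanifold $M_+$. For integers $j\ge1$ set
\begin{equation}\label{mu}
\mu_j=\frac{\sqrt{(8j+28)^2-63}-27}{4}.
\end{equation}
The number under the root lies strictly between $(8j+27)^2$ and $(8j+28)^2$. So $\mu_j$ is irrational and $2j<\mu_j<2j+\frac14$. In \S\S\ref{sJ}--\ref{sA} we prove

\begin{thm}\label{t2}
For each $j\ge1$ there is an area-minimizing hypersurface $T_j$ in a ball $\Omega\subset\R^{32}$ about the origin whose singular set is
\[
S_j=\{y\in\Omega:\ P(y)=z(|y|)\,e\}.
\]
Here $e\in\R^8$ is a unit vector, and $z$ is a $C^1$ function such that
\[
z(t)=\varepsilon\,t^{2\mu_j}(1+o(1))\qquad(t\to0)
\]
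for some $\varepsilon>0$. The set $S_j\setminus\{0\}$ is a $C^1$ submanifold of dimension $24$.
\end{thm}

\begin{rem}
The tangent cone of $T_j$ at the origin is the pull-back of the Simons cone by $P$. This cone was shown to be minimizing by Riedler \cite{R}, and strictly minimizing by Cui \cite{C}. Its singular set is $C(M_+)$. What is new here is that the singular set can be moved off this algebraic cone at an irrational rate while the hypersurface stays minimizing.
\end{rem}

In \S\ref{sS} we deduce Theorem \ref{t1}, by way of

\begin{thm}\label{t3}
Every $C^\infty$ arc in $S_j$ issuing from the origin vanishes there to infinite order. All the $S_j$ have tangent cone $C(M_+)$ at the origin, but no two of their germs are $C^\infty$ diffeomorphic.
\end{thm}

\begin{rem}
The sets $S_j$ have integer dimension, and we do not decide whether Euclidean singular sets can be fractal. Nor do we claim that $31$ is the least dimension in Theorem \ref{t1}.
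\end{rem}

\noindent\textbf{Question.} Is the singular set of a Euclidean area-minimizing hypersurface always locally definable in some o-minimal structure? By Theorem \ref{t2}, the structure would have to contain irrational powers.

\medskip
In \S\ref{sP} we reduce the problem to a weighted area functional on $\R^{17}$. A cylinder over the Simons cone is stationary for it, and the weight makes the growth rates of its Jacobi fields irrational. We solve the Jacobi equation in \S\ref{sJ} and the nonlinear equation in \S\ref{sM}. The scheme is that of Caffarelli--Hardt--Simon \cite{CHS}, except that the axis of the cylinder has to move; compare \cite{Sz,MP} for analysis on cylinders. In \S\ref{sA} we prove the minimizing property by a subcalibration, and \S\ref{sS} treats the singular sets. One elementary inequality is left to the Appendix.

\section{Preliminaries}\label{sP}

\subsection{Clifford systems}
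We refer to \cite{FKM} for the following facts. There are symmetric endomorphisms $P_1,\dots,P_8$ of $\R^{32}$ with $P_iP_k+P_kP_i=2\delta_{ik}\mathrm{Id}$. They are traceless, and $|P(y)|\le|y|^2$. The level sets of $|P|$ in $S^{31}$ form an isoparametric foliation with four principal curvatures and multiplicities $(7,8)$. Its focal submanifolds
\[
M_+=\{P=0\}\cap S^{31},\qquad M_-=\{|P|=1\}\cap S^{31}
\]
have dimensions $23$ and $22$. For a unit vector $e\in\R^8$ write $P_e=\sum e_iP_i$. If $y_0\in M_+$, then $P_ey_0$ is a unit normal to $C(M_+)$ at $y_0$, and
\begin{equation}\label{geo}
P(\cos\theta\,y_0+\sin\theta\,P_ey_0)=\sin2\theta\ e .
\end{equation}

\subsection{Reduction to $\R^{17}$}
Write $X=(x,\eta)\in\R^8\times\R^9$, and put $r=|x|$ and $R=|X|$. We call $\{r=0\}$ the \emph{axis}. For a hypersurface of $\R^{17}\setminus\{0\}$ with unit normal $n$, let $H=\dv n$ and
\[
H_*=H-\frac{X\cdot n}{2R^2}.
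\]
This is the mean curvature for the density $R^{-1/2}$. For a function $F$ with $\nabla F\ne0$, let $H_*[F]$ be the value of $H_*$ on its level sets, with $n=\nabla F/|\nabla F|$.

Put $\rho(y)=\sqrt{|y|^4-|P(y)|^2}$, which vanishes exactly on $C(M_-)$. If $F$ is invariant under $O(9)$ acting on $\eta$, define its \emph{lift} by
\[
\hat F(y)=F\big(P(y),\rho(y)\eta_*\big),\qquad |\eta_*|=1 .
\]
Thus $\hat x=P$ and $\hat R=|y|^2$. The next lemma is a form of the description of Clifford foliations in \cite{Ra}; see also \cite{R}.

\begin{lem}\label{red}
Off $C(M_-)$ the map $(P,\rho)$ is a submersion. There, if $F$ is $C^2$ and $\nabla F\neq0$,
\[
|\nabla\hat F|^2=4R\,|\nabla F|^2,\qquad
\dv\frac{\nabla\hat F}{|\nabla\hat F|}=2\sqrt R\ H_*[F],
\]
with the right sides lifted. If $F$ is smooth on an invariant open set not containing $0$, then $\hat F$ is smooth, and the formulas hold on $C(M_-)$ too.
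\end{lem}

\begin{proof}
On $\R^{17}$ we have
\[
\nabla x_i\cdot\nabla x_k=\delta_{ik},\quad \nabla x_i\cdot\nabla R=\frac{x_i}R,\quad |\nabla R|^2=1,\quad \Delta x_i=0,\quad\Delta R=\frac{16}R .
\]
By the Clifford relations, the same five expressions for $\hat x_i$ and $\hat R$ on $\R^{32}$ are $4R$ times these. In particular the Gram matrix of the gradients of $\hat x_i,\hat R$ is nonsingular where $r<R$.

Invariant functions are functions of $(x,R)$. So the chain rule shows that lifting multiplies inner products of gradients, and Laplacians, by $4R$. This gives both formulas. Finally, by Whitney's theorem on even functions \cite{W}, a smooth invariant $F$ is a smooth function of $(x,|\eta|^2)$, and $\rho^2$ is a polynomial.
\end{proof}

\subsection{Subcalibrations}
We use the method of De Philippis and Paolini \cite{DP} in the following form.

\begin{lem}\label{sub}
Let $\Omega\subset\R^N$ be a ball and $Z\subset\Omega$ a relatively closed set with $\mathcal H^{N-1}(Z)=0$. Let $G\in C^2(\Omega\setminus Z)$ have nonvanishing gradient, and put $\mathbf n=\nabla G/|\nabla G|$. If $G\dv\mathbf n\ge0$, then $E=\{G<0\}$ has locally finite perimeter and minimizes perimeter in $\Omega$.
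\end{lem}

\begin{proof}
Fix a ball $B\Subset\Omega$. Since $\mathcal H^{N-1}(Z)=0$, there are smooth $0\le\psi_k\le1$ which vanish near $Z\cap\overline B$, tend to $1$ off $Z$, and satisfy $\int|\nabla\psi_k|\to0$. For $0\le\phi\in C_c^1(B)$,
\[
\int_{\{G=0\}}\phi\psi_k=\int_E\dv(\phi\psi_k\mathbf n)\le\int|\nabla(\phi\psi_k)| .
\]
So $\{G=0\}$ has locally finite area, and this area is the perimeter of $E$.

Now let $E'\triangle E\Subset B$. Since $(1_{E'}-1_E)\dv\mathbf n\ge0$,
\[
-\int|\nabla\psi_k|\le\int(1_{E'}-1_E)\dv(\psi_k\mathbf n)\le \mathrm{Per}(E';B)-\int_{\{G=0\}\cap B}\psi_k .
\]
Let $k\to\infty$.
\end{proof}

\section{The Jacobi equation on the Simons cylinder}\label{sJ}

\subsection{Jacobi fields of irrational degree}
Write $x=(U,V)\in\R^4\times\R^4$, and let
\[
\C=\{|U|=|V|,\ r>0\}\subset\R^{17},\qquad \nu=(U,-V,0)/r .
\]
Points of $\C$ have the form $(r\omega,\eta)$ with $\omega\in\Sigma=S^3(\frac1{\sqrt2})\times S^3(\frac1{\sqrt2})$. The vector $\nu$ is a unit normal, and $H=H_*=0$ on $\C$. Under a variation with normal speed $v$, the first variations of $H$ and $H_*$ are $-Jv$ and $-Lv$, where
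\[
J=\Delta_\C+\frac6{r^2},\qquad L=J-\frac{R\partial_R-1}{2R^2}.
\]

Let $O(3)\times O(3)\times O(9)$ act on $(U,V,\eta)$, fixing the coordinates $U_1$ and $V_1$. A function on $\C$ is \emph{admissible} if it is invariant under this group and odd under the interchange of $U$ and $V$. Equivalently, the vector field $v\nu$ is equivariant under all these maps.

Let $e\in\R^8$ be the unit vector with $x\cdot e=(U_1+V_1)/\sqrt2$, and put
\[
\varphi=\nu\cdot e=\frac{U_1-V_1}{\sqrt2\,r}.
\]
The admissible eigenfunctions of $-\Delta_\Sigma$ are the antisymmetrized products of zonal harmonics of degrees $a>b\ge0$. Their eigenvalues are $2a(a+2)+2b(b+2)$. List them as $\varphi_0=\varphi,\varphi_1,\varphi_2,\dots$, all with the same $L^2$ norm, and write the eigenvalues as $6+\lambda_i$. Then
\begin{equation}\label{gap}
\lambda_0=0,\qquad \lambda_i\ge10\ \ (i\ge1),\qquad\lambda_i\to\infty .
\end{equation}

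A function of $(r,\eta)$ may be viewed as a function on $\C$, on $\R^{17}$, or on $\R^{16}=\R^7\times\R^9$, radial in the first factor. For such a function $g$,
\begin{equation}\label{sep}
L(g\varphi_i)=\varphi_i\Big(L_0-\frac{\lambda_i}{r^2}\Big)g,\qquad L_0=\Delta_{\R^{16}}-\frac{R\partial_R-1}{2R^2}.
\end{equation}
With $t=\log R$,
\begin{equation}\label{pol}
R^2L_0=\Big(\partial_t+\frac{27}4\Big)^2-\frac{721}{16}+\Delta_{S^{15}} .
\end{equation}

Fix $j\ge1$ from now on, and write $\mu=\mu_j$. There is a harmonic polynomial on $\R^{16}$ of the form
\[
p=\sum_{k=0}^jc_k\,r^{2k}|\eta|^{2j-2k},\qquad c_0=1,
\]
since $\Delta p=0$ determines the $c_k$ recursively. By \eqref{mu}, $(4\mu+27)^2=721+32j(2j+14)$. Hence \eqref{pol} shows that
\begin{equation}\label{v0}
v_*=\zeta_*\varphi,\qquad \zeta_*=R^{\mu-2j}p,
\end{equation}
solves $Lv_*=0$. On the axis, $\zeta_*=|\eta|^\mu$.

\subsection{Weighted spaces}
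Let $[w]_{k,X}$ denote the $C^{k,1/2}$ norm of $w$ on the ball of radius $r(X)/4$ about $X$, computed after dividing distances by $r(X)$. Every admissible function splits as
\[
v=\zeta\varphi+u,
\]
where $\zeta=\zeta(r,\eta)$ and $u$ is orthogonal to $\varphi$ on each copy of $\Sigma$.

For $\tau>2$, let $\mathcal X_\tau$ be the Banach space of admissible $v$ for which there is a constant $K$ such that, at every point,
\begin{equation}\label{X}
\begin{gathered}
|\zeta|\le KR^\tau,\qquad|\nabla\zeta|\le KR^{\tau-1},\\
[\nabla^2\zeta]_{1,X}\le Kr^{-1/2}R^{\tau-3/2},\qquad [u]_{3,X}\le Kr^{3/2}R^{\tau-3/2}.
\end{gathered}
\end{equation}
The norm $\|v\|_\tau$ is the least such $K$. The three ways of viewing $\zeta$ give equivalent norms, because in each case the Hessian consists of $\zeta_r/r$ and the second derivatives in $(r,\eta)$. Note that $v_*\in\mathcal X_\mu$.

Likewise let $\mathcal Y_\tau$ be the space of admissible $h$ with
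\[
[h]_{1,X}\le Kr^{-1/2}R^{\tau-3/2},
\]
normed by the least $K$. Below, $C$ denotes constants depending only on $j$, $\tau$ and fixed cutoff functions.

\subsection{A right inverse}

\begin{prop}\label{inv}
For all $\tau>2$ outside a discrete set, there is a bounded linear map $\mathcal G:\mathcal Y_\tau\to\mathcal X_\tau$ with $L\mathcal Gh=h$.
\end{prop}

\begin{proof}
Let $h=\sum h_i\varphi_i$ have norm $K$. We look for $v=\sum v_i\varphi_i$.

\medskip
1. \emph{A weak solution.} Consider
\[
\mathcal A_i=-\Delta_{S^{15}}+\lambda_i/r^2
\]
on $O(7)\times O(9)$-invariant functions on $S^{15}$. The set $\{r=0\}$ has codimension $7$, so by Hardy's inequality the form domain of $\mathcal A_i$ is $H^1$. Each $\mathcal A_i$ has compact resolvent, and $\mathcal A_i\ge\lambda_i$. By \eqref{gap}, the operator
\[
\mathcal B=\bigoplus_i\Big(\mathcal A_i+\frac{721}{16}\Big)^{1/2}
\]
has discrete spectrum. Suppose that $c=\tau+\frac{27}4$ is not in it.

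Put $v=R^\tau\tilde v$ and $h=R^{\tau-2}\tilde h$. By \eqref{sep} and \eqref{pol}, the equation becomes
\[
\big((\partial_t+c)^2-\mathcal B^2\big)\tilde v=\tilde h .
\]
Since $r^{-1/2}\in L^2(S^{15})$, we have $\sup_t\|\tilde h(t)\|_{L^2}\le CK$. Define
\[
\tilde v=\tfrac12\mathcal B^{-1}\big[(\partial_t+c-\mathcal B)^{-1}-(\partial_t+c+\mathcal B)^{-1}\big]\tilde h .
\]
On each eigenspace, $(\partial_t+k)^{-1}$ means convolution with $e^{-kt}1_{t>0}$ if $k>0$, and with $-e^{-kt}1_{t<0}$ if $k<0$. The resulting operator-valued kernels have norm at most $e^{-d|t|}$ for some $d>0$. Therefore
\begin{equation}\label{H1}
\sup_t\big(\|\mathcal B\tilde v\|_{L^2}+\|\partial_t\tilde v\|_{L^2}\big)\le CK .
\end{equation}
Each $v_i$ lies in $H^1_{loc}(\R^{16}\setminus\{0\})$ and solves $(L_0-\lambda_i r^{-2})v_i=h_i$ weakly there, across the axis as well. By elliptic regularity, $Lv=h$ classically on $\C$. We set $\mathcal Gh=v$.

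The hypothesis and \eqref{H1} are invariant under scaling, so it suffices to prove \eqref{X} at points with $R=1$. For $r\ge\frac18$ this follows from interior Schauder estimates. We may therefore work near the part of the axis where $\frac12\le|\eta|\le2$.

\medskip
2. \emph{The component $\zeta=v_0$.} Here $L_0\zeta=h_0$, with $|h_0|\le CKr^{-1/2}$ and $|\nabla h_0|\le CKr^{-3/2}$. We have $h_0=\dv\mathbf F$ on $\R^{16}$, where
\[
\mathbf F=r^{-6}\Big(\int_0^r s^6h_0(s,\eta)\,ds\Big)\nabla r .
\]
Since $|\mathbf F|\le CKr^{1/2}$ and $|\nabla\mathbf F|\le CKr^{-1/2}$, the $C^{0,1/2}$ norm of $\mathbf F$ is at most $CK$. Interior estimates for equations in divergence form \cite[\S\S8.6, 8.11]{GT} and \eqref{H1} give $\|\zeta\|_{C^{1,1/2}}\le CK$.

Let $\ell$ be the first order Taylor polynomial of $\zeta$ at $X$. On the ball of radius $r(X)/2$ about $X$ we have $|\zeta-\ell|\le CKr^{3/2}$ and $L_0(\zeta-\ell)=h_0-L_0\ell$. Schauder estimates on this ball give $[\nabla^2\zeta]_{1,X}\le CKr^{-1/2}$.

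\medskip
3. \emph{The component $u$.} Let $m=(\sum_{i\ge1}v_i^2)^{1/2}$. By \eqref{H1}, its local $H^1$ norm is at most $CK$. Put $L_1=L_0-10r^{-2}$. Then, weakly,
\begin{equation}\label{kato}
L_1m\ge-CKr^{-1/2}.
\end{equation}
To see this, let $m_\delta=(\delta^2+\sum_{1\le i\le I}v_i^2)^{1/2}$ and take a test function $\phi\ge0$. Test the $i$-th equation with $\phi v_i/m_\delta$, sum over $1\le i\le I$, and use \eqref{gap}. Then let $\delta\to0$ and $I\to\infty$.

On the other hand, $\Delta_{\R^{16}}r^{3/2}=\frac{39}4r^{-1/2}$, so
\begin{equation}\label{bar}
L_1r^{3/2}\le-\tfrac14r^{-1/2}.
\end{equation}
By \eqref{kato} and \eqref{bar}, $(m-CKr^{3/2})_+$ is a subsolution of $L_0$ for a suitable $C$. Local boundedness of subsolutions \cite[Theorem 8.17]{GT} gives $m\le CK$.

Now fix $\eta_0$ with $\frac12\le|\eta_0|\le2$. On $D=\{r<\frac14,\ |\eta-\eta_0|<\frac14\}$ consider
\[
b=C_1Kr^{3/2}+C_2K|\eta-\eta_0|^2 .
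\]
Choose first $C_2$ and then $C_1$ large. Then $b\ge m$ near $\partial D$ and, by \eqref{bar}, $L_1b\le L_1m$ in $D$. The weak maximum principle applies, because
\[
L_1=R^{1/2}\dv(R^{-1/2}\nabla\,\cdot\,)+\tfrac12R^{-2}-10r^{-2}
\]
has a negative zeroth order coefficient. Hence $m(r,\eta_0)\le C_1Kr^{3/2}$ for $r<\frac14$.

So the mean square of $u$ on the ball of radius $r(X)/2$ about $X$ is at most $CK^2r^3$. Since $Lu=h-h_0\varphi$, interior estimates give $[u]_{3,X}\le CKr^{3/2}$.
\end{proof}

\section{Minimal hypersurfaces with a displaced axis}\label{sM}

\subsection{The displacement}
Let $v=\zeta\varphi+u\in\mathcal X_\mu$ and $K=\|v\|_\mu$. We want to translate each cross-section of $\C$ by $\zeta e$. This shears the cylinder, and the shear creates a mean curvature of order $|\nabla\zeta|^2/r$, which is too singular for $\mathcal Y_\tau$. We cancel it by a stretch in the direction $e$. The stretch is built from a mollification of $\nabla\zeta$, so that no derivative is lost.

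Integrating the Hessian bound in \eqref{X} along paths which first move away from the axis, we get
\begin{equation}\label{hol}
|\nabla\zeta(X)-\nabla\zeta(X')|\le CK|X-X'|^{1/2}(|X|+|X'|)^{\mu-3/2}.
\end{equation}
Thus $\zeta$ is $C^1$ on $\R^{17}$, and along the axis its gradient is tangent to the axis. Fix a radial $\phi\in C_c^\infty(\R^9)$, supported in the unit ball and with integral $1$. Put
\[
\xi(r,\eta)=\int_{\R^9}\nabla_\eta\zeta(0,\eta+r\theta)\,\phi(\theta)\,d\theta,\qquad\kappa=\sqrt{1+|\xi|^2}-1 .
\]
Derivatives of the kernel have integral zero. So \eqref{hol} gives, for $1\le k\le4$,
\begin{equation}\label{xi}
|\xi|\le CKR^{\mu-1},\qquad|\xi-\nabla\zeta|+r^k|D^k\xi|\le CKr^{1/2}R^{\mu-3/2}.
\end{equation}

On $\C$ define
\begin{equation}\label{W}
W=\big(\zeta+\kappa\,(x\cdot e)\big)e+u\nu,\qquad\Phi=\mathrm{id}+W .
\end{equation}
The first term of $W$ makes sense on all of $\R^{17}$. To extend the second, let
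\[
q=\frac{|U|^2-|V|^2}{r^2},\qquad \pi(U,V,\eta)=\Big(\frac{rU}{\sqrt2|U|},\frac{rV}{\sqrt2|V|},\eta\Big).
\]
Replace $u\nu$ by $\psi(q)\,(u\nu)\circ\pi$, where $\psi$ is an even cutoff function supported in $[-\frac12,\frac12]$ with $\psi(0)=1$.

Then $\Phi$ is continuous and equivariant, and it preserves $\eta$. By \eqref{X} and \eqref{xi}, for $K\le1$ and $R\le4$ we have, off the axis,
\begin{equation}\label{West}
R^{-1}|W|+|DW|+r|D^2W|+r^2|D^3W|\le CKR^{\mu-1}.
\end{equation}

\subsection{The error term}
Let $K$ be small. For $X\in\C$ with $R\le4$, let $\mathcal M(v)(X)$ be the value of $H_*$ for $\Phi(\C)$ at $\Phi(X)$. Put
\[
Q(v)=\mathcal M(v)+Lv .
\]
By equivariance $Q(v)$ is admissible, and $Q(0)=0$.

\begin{lem}\label{err}
If $\|v\|_\mu$ and $\|v'\|_\mu$ are small, then at points with $R\le3$
\[
[Q(v)-Q(v')]_{1,X}\le C\big(\|v\|_\mu+\|v'\|_\mu\big)\|v-v'\|_\mu\ r^{-1/2}R^{2\mu-5/2}.
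\]
\end{lem}

\begin{proof}
Fix $X_0\in\C$ with $R_0\le3$, and let a subscript $0$ denote values at $X_0$. Put
\[
a=R_0^{\mu-1},\qquad b=r_0^{1/2}R_0^{\mu-3/2}\le a .
\]
Say that a function $Y(v)$ is $\mathcal O_k(c)$ if $Y(0)=0$ and
\[
[Y(v)-Y(v')]_{k,X_0}\le Cc\,\big(\|v\|_\mu+\|v'\|_\mu\big)\|v-v'\|_\mu .
\]
We must show that $Q=\mathcal O_1(ab/r_0)$. The two terms of $H_*$ are treated separately.

\medskip
\textbf{(I)} \emph{The term $H$.} Consider the affine map
\[
\Phi_0(X)=X+\big(\zeta(X_0)+\xi_0\cdot(\eta-\eta_0)+\kappa_0\,(x\cdot e)\big)e .
\]
It preserves $\eta$ and the part $x^\perp$ of $x$ orthogonal to $e$. Up to a constant, the old coordinate $x\cdot e$ is expressed in the new coordinates by
\[
\frac{x\cdot e-\xi_0\cdot\eta}{\sqrt{1+|\xi_0|^2}} .
\]
This linear function has unit gradient, orthogonal to the $x^\perp$ directions. Hence $\Phi_0(\C)$ is congruent to $\C$, and so has $H=0$.

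On $\C$ write $\Phi-\Phi_0=r_0E$ and $E=E_1+E_2$, where
\[
r_0E_1=\big(\zeta-\zeta(X_0)-\xi_0\cdot(\eta-\eta_0)\big)e+u\nu,\qquad r_0E_2=(\kappa-\kappa_0)(x\cdot e)\,e .
\]
The field $E_1$ is linear in $v$. By \eqref{X} and \eqref{xi}, $[E_1]_{3,X_0}\le Cb\|v\|_\mu$. Moreover
\[
\kappa-\kappa_0=\frac{(\xi+\xi_0)\cdot(\xi-\xi_0)}{\sqrt{1+|\xi|^2}+\sqrt{1+|\xi_0|^2}},
\]
so \eqref{xi} gives $E_2=\mathcal O_3(ab)$.

Rescale the ball about $X_0$ by $1/r_0$. The rescaled pieces of $\C$ form a compact family, indexed by $\Sigma$. On such a piece, $r_0H=\mathcal F(\xi_0,E)$, where $\mathcal F$ is a smooth map from a neighborhood of $0$ in $\R^9\times C^{3,1/2}$ to $C^{1,1/2}$. We have just seen that $\mathcal F(\xi_0,0)=0$. Therefore
\[
\mathcal F(\xi_0,E)=-r_0^2J(E\cdot\nu)+\mathcal F_1(\xi_0,E)E,
\]
where $\mathcal F_1$ is smooth and operator-valued, with $\mathcal F_1(0,0)=0$. The last term is $\mathcal O_1(ab)$, and so is $r_0^2J(E_2\cdot\nu)$.

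Finally, $J(\ell\varphi)=0$ for every affine function $\ell$ of $\eta$. Hence $J(r_0E_1\cdot\nu)=Jv$, and
\[
H=-Jv+\mathcal O_1(ab/r_0).
\]

\medskip
\textbf{(II)} \emph{The density term.} If $n$ is the unit normal of $\Phi(\C)$, then $-\Phi\cdot n/(2|\Phi|^2)$ is $R^{-1}$ times a smooth function of $(X/R,\,x/r,\,W/R,\,DW)$. It vanishes for $W=0$, and its part linear in $W$ is
\[
\frac{R\partial_R-1}{2R^2}\,(W\cdot\nu),\qquad\text{where}\quad W\cdot\nu=v+\kappa\,(x\cdot e)\varphi .
\]
By \eqref{X} and \eqref{xi}, each of $W/R$ and $DW$ is the sum of a term $\mathcal O_1(a^2)$, coming from $\kappa$, and a term linear in $v$ with $[\,\cdot\,]_{1,X_0}\le Ca\|v\|_\mu$. So the density term equals
\[
\frac{R\partial_R-1}{2R^2}\,v+\mathcal O_1(a^2/R_0).
\]
Since $a/R_0\le b/r_0$, adding \textbf{(I)} and \textbf{(II)} proves the lemma.
\end{proof}

\subsection{Existence}

\begin{prop}\label{ex}
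There is $\tau>\mu$ with the following property. For all small $\varepsilon>0$ there is $v\in\mathcal X_\mu$ with $\|v\|_\mu\le C\varepsilon$ such that $\mathcal M(v)=0$ on $\C\cap B_1$ and
\begin{equation}\label{asy}
\big|\zeta(0,\eta)-\varepsilon|\eta|^\mu\big|\le C\varepsilon^2|\eta|^\tau\qquad(|\eta|\le1).
\end{equation}
\end{prop}

\begin{proof}
Choose $\tau\in(\mu,2\mu-1)$ for which Proposition \ref{inv} holds. Let $\chi=\chi(R)$ be a cutoff function equal to $1$ for $R\le1$ and to $0$ for $R\ge2$. Multiplication by $\chi$ is bounded from $\mathcal X_\tau$ to $\mathcal X_\mu$. On the ball $\|w\|_\tau\le\varepsilon$ consider the map
\[
w\longmapsto\mathcal G\big(\chi\,Q(\varepsilon v_*+\chi w)\big).
\]
For $R\le3$ we have $R^{2\mu-5/2}\le CR^{\tau-3/2}$. So by Lemma \ref{err} this map takes values of norm at most $C\varepsilon^2$, and it has Lipschitz constant at most $C\varepsilon$. For small $\varepsilon$ it has a fixed point $w$, with $\|w\|_\tau\le C\varepsilon^2$.

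Put $v=\varepsilon v_*+\chi w$. In $B_1$ we have $Lv=Lw=Q(v)$, that is, $\mathcal M(v)=0$. Estimate \eqref{asy} follows from \eqref{v0}.
\end{proof}

\section{The minimizing property}\label{sA}

Let $v$ be as in Proposition \ref{ex}, with $\varepsilon$ small. By \eqref{West}, $\Phi$ is a bi-Lipschitz map of $B_1$ onto an open set containing $B_{1/2}$. It is a $C^3$ diffeomorphism off the axis.

\subsection{A subcalibration}
Put
\[
f=q\,r^{7/2}R^{1/2},\qquad F=f\circ\Phi^{-1},
\]
with $f=0$ on the axis. Potentials with radial multipliers of this kind were used for the cone itself in \cite{C}. Subcalibrations for perturbed cylinders appear in \cite{L2}.

\begin{lem}\label{sign}
In $B_{1/2}$, off the image of the axis, $\nabla F\ne0$ and $F\,H_*[F]\ge0$.
\end{lem}

\begin{proof}
Let $n=\nabla f/|\nabla f|$. By the Appendix, $\nabla f\neq0$ off the axis, $|D^kn|\le Cr^{-k}$ for $k=1,2$, and
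\begin{equation}\label{strict}
q\,H_*[f]\ge\frac{q^2}{16\,r}.
\end{equation}
The unit normal to the level set of $F$ at $\Phi(X)$ is the normalization of $(I+DW)^{-\mathsf T}n$. Hence
\[
H_*[F]\circ\Phi=A_1(n,DW)\cdot Dn+A_2(n,DW)\cdot D^2W+R^{-1}A_3(X/R,\,n,\,W/R,\,DW),
\]
with $A_1,A_2,A_3$ smooth. For $W=0$ the right side is $H_*[f]$. So by \eqref{West}, the difference $\mathcal E=H_*[F]\circ\Phi-H_*[f]$ satisfies
\[
|D\mathcal E|\le C\varepsilon r^{-2}.
\]

On $\C\cap B_1$ both terms of $\mathcal E$ vanish, the first by Proposition \ref{ex}. Any point off the axis is joined to $\C$ by a circular arc of length at most $r|q|$, along which $r$ and $\eta$ are constant. Thus $|\mathcal E|\le C\varepsilon|q|/r$. By \eqref{strict}, for small $\varepsilon$ the function $H_*[F]\circ\Phi$ has the sign of $q$, which is the sign of $f$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Let $\Omega=\{|y|^2<\frac12\}\subset\R^{32}$. The function $F$ is $O(9)$-invariant, so it has a lift $\hat F$ on $\Omega$. Put $T_j=\{\hat F=0\}$.

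Write $\zeta(0,\eta)=g(|\eta|)$. By \eqref{W}, $\Phi(0,\eta)=(g(|\eta|)e,\eta)$. So the image of the axis lifts to
\[
S_j=\{y\in\Omega:\ P(y)=g(\rho(y))\,e\}.
\]
This set meets $C(M_-)$ only at the origin. Since $g$ is $C^1$ and $(P,\rho)$ is a submersion, $S_j\setminus\{0\}$ is a $C^1$ submanifold of dimension $24$.

We have $g(0)=0$ and $|g'|\le C\varepsilon$. So the equation $\rho^2+g(\rho)^2=t^4$ determines $\rho$ as a $C^1$ function of $t$, and $\rho=t^2(1+o(1))$ by \eqref{asy}. Setting $z(t)=g(\rho(t))$ gives the description of $S_j$ and the asymptotics stated in the theorem. Three things remain to be checked.

\medskip
1. \emph{$T_j$ is smooth off $S_j$.} The hypersurface $\Phi(\C\cap B_1)$ is $C^3$ and has $H_*=0$, so it is smooth. Its signed distance function is $O(9)$-invariant and is smooth nearby. By Lemma \ref{red}, the lift of this function is smooth with nonzero gradient, and it defines $T_j\setminus S_j$. The function $\hat F$ changes sign across $T_j\setminus S_j$.

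\medskip
2. \emph{$T_j$ is singular at every point of $S_j$.} Near a point of $S_j\setminus\{0\}$, the map $(P,\rho)$ is a submersion, and $\Phi$ induces a homeomorphism in the variables $(x,|\eta|)$. So $T_j$ is locally homeomorphic to $C(S^3\times S^3)\times\R^{24}$, with the point on the vertex set. The local homology there is not that of a manifold. By \eqref{geo} the origin is a limit of such points, so it is singular too. This description also shows that $T_j\setminus S_j$ is dense in $T_j$. Thus $T_j$ is the support of the boundary of $E=\{\hat F<0\}$.

\medskip
3. \emph{$E$ minimizes perimeter.} The closed set $Z=(S_j\cup C(M_-))\cap\Omega$ has $\mathcal H^{31}(Z)=0$. Off $Z$, Lemmas \ref{red} and \ref{sign} give $\nabla\hat F\neq0$ and
\[
\hat F\,\dv\frac{\nabla\hat F}{|\nabla\hat F|}\ge0 .
\]
Lemma \ref{sub} now applies. \hfill$\Box$

\section{The singular sets}\label{sS}

Both proofs below use a consequence of Taylor's theorem. A $C^\infty$ function on $[0,\delta)$ cannot equal $t^\beta(w+o(1))$ with $w\neq0$ unless $\beta$ is an integer.

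\subsection{Proof of Theorem \ref{t3}}
Let $c$ be a $C^\infty$ arc in $S_j$ with $c(0)=0$. Suppose that it vanishes to finite order, so that $|c(t)|=\alpha t^k(1+o(1))$ with $\alpha>0$ and $k\ge1$ an integer. Then the smooth function $P(c(t))$ equals
\[
t^{2k\mu_j}\big(\varepsilon\alpha^{2\mu_j}e+o(1)\big).
\]
This is impossible, as $\mu_j$ is irrational.

Next let $y_0\in M_+$, and define a small angle $\theta(t)$ by $t^2\sin2\theta=z(t)$. By \eqref{geo}, the curve
\[
c(t)=t(\cos\theta\,y_0+\sin\theta\,P_ey_0)=ty_0+\tfrac\varepsilon2\,t^{2\mu_j-1}P_ey_0+o(t^{2\mu_j-1})
\]
lies in $S_j$. Since also $P(y)=o(|y|^2)$ on $S_j$, the tangent cone of $S_j$ at the origin is exactly $C(M_+)$.

Finally, suppose that a smooth local diffeomorphism $\Theta$ fixing $0$ carries $S_j$ to $S_k$, with $j<k$. Then $A=d\Theta_0$ preserves $C(M_+)$. As $P_ey_0$ is not tangent to this cone at $y_0$, its image under $A$ is not tangent at $Ay_0$. So $w=dP_{Ay_0}(AP_ey_0)\ne0$. Expanding along the curve above,
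\[
P(\Theta(c(t)))=P(\Theta(ty_0))+\tfrac\varepsilon2\,t^{2\mu_j}w+o(t^{2\mu_j}).
\]
The left side is $O(t^{2\mu_k})$, because $\Theta(c(t))\in S_k$. Hence the smooth function $P(\Theta(ty_0))$ equals $t^{2\mu_j}(-\frac\varepsilon2w+o(1))$, which is again impossible. \hfill$\Box$

\subsection{Proof of Theorem \ref{t1}}
We use three standard facts about subanalytic sets; see \cite{H,BM,DM}.
\begin{itemize}
\item[-] A point in the closure of a subanalytic set $A$, but not in $A$, is the initial point of a real analytic arc $\gamma$ with $\gamma(t)\in A$ for $t>0$.
\item[-] The points at which a subanalytic set fails to be a $C^1$ submanifold form a subanalytic set.
\item[-] If an analytic arc $\gamma$ avoids a closed subanalytic set for $t>0$, then its distance from that set is at least $t^N$ for some $N$ and all small $t$.
\end{itemize}

Let $d=n-31$. Near the origin, $T_1\times\R^d$ is area-minimizing in $\R^{n+1}$. Its singular set is $S_1\times\R^d$, of dimension $24+d=n-7$.

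The cone $C(M_+)$ is not a linear space. Indeed it has dimension $24$, whereas a subspace on which $\langle P_1y,y\rangle$ vanishes has dimension at most $16$. So by Theorem \ref{t3}, the set $S_1\times\R^d$ fails to be a $C^1$ submanifold exactly along $\{0\}\times\R^d$.

Suppose that $A=\Theta(S_1\times\R^d)$ is subanalytic near $\Theta(0)$ for some smooth local diffeomorphism $\Theta$. Then $A_0=\Theta(\{0\}\times\R^d)$ is subanalytic there too. Hence there is an analytic arc $\gamma$ from $\Theta(0)$ into $A\setminus A_0$, and $\operatorname{dist}(\gamma(t),A_0)\ge t^N$ for small $t$. The $\R^{32}$-component of $\Theta^{-1}\circ\gamma$ is then a $C^\infty$ arc in $S_1$ which vanishes only to finite order at the origin. This contradicts Theorem \ref{t3}. \hfill$\Box$

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We verify the properties of $f=q\,r^{7/2}R^{1/2}$ used in Lemma \ref{sign}.

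\begin{prop*}
Off the axis, $\nabla f\ne0$, the field $n=\nabla f/|\nabla f|$ satisfies $|D^kn|\le Cr^{-k}$ for $k=1,2$, and $q\,H_*[f]\ge q^2/(16r)$.
\end{prop*}

\begin{proof}
Put $s=r/R\in(0,1]$ and $\mathbf a=\frac72\nabla r+\frac s2\nabla R$. The function $q$ is a spherical harmonic of degree $2$ in $x$. Its gradient is orthogonal to $\nabla r$ and $\nabla R$, and
\[
r^2|\nabla q|^2=4(1-q^2),\qquad r^2\Delta q=-16q .
\]
So $\nabla f$ is a positive multiple of $Y=r\nabla q+q\,\mathbf a$, and
\[
|Y|^2=4(1-q^2)+q^2|\mathbf a|^2,\qquad|\mathbf a|^2=\tfrac{49}4+\tfrac{15}4s^2 .
\]
In particular $2\le|Y|\le4$, which gives the first two assertions.

Direct computation yields
\[
r\dv Y=q\big(\tfrac{17}2+8s^2\big),\qquad \frac{r\,X\cdot Y}{2R^2}=2qs^2,
\]
and
\[
\tfrac r2\,Y\cdot\nabla|Y|^2=q\Big[4(1-q^2)(|\mathbf a|^2-4)+\tfrac{105}8\,q^2s^2(1-s^2)\Big].
\]
Since $\frac{105}8s^2(1-s^2)<4<|\mathbf a|^2(|\mathbf a|^2-4)$, the bracket is at most $|Y|^2(|\mathbf a|^2-4)$. Hence, for $q\ne0$,
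\[
\frac{r|Y|}{q}\,H_*[f]\ \ge\ \tfrac{17}2+6s^2-\big(|\mathbf a|^2-4\big)=\tfrac14+\tfrac94s^2 .
\]
As $|Y|\le4$, the inequality follows.
\end{proof}

\end{document}
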